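\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ws}{W^s_{\mathrm{loc}}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Partially hyperbolic H\'enon maps of arbitrary Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a complex H\'enon map with $|\Jac f|\le 1$ that has a dominated splitting over the closure $J^*$ of its saddle points. We prove that $J=J^*$, that $f$ has finitely many Fatou components, each an attracting or parabolic basin, and that $f$ is hyperbolic unless it has a parabolic cycle. For dissipative maps this was known only when $|\Jac f|<(\deg f)^{-2}$.
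\end{abstract}

\maketitle

\section{Introduction}

A complex H\'enon map is a finite composition of automorphisms of $\C^2$ of the form
$$
(x,y)\mapsto (P(x)-ay,\,x),\qquad \deg P\ge 2,\quad a\neq 0 .
$$
We write $d$ for the degree of such a map $f$ and $b$ for its constant Jacobian. Passing to $f^{-1}$ if necessary, one may assume $|b|\le 1$. There are two natural Julia sets: the set $J$ where neither the forward nor the backward iterates are normal, and the closure $J^*\subset J$ of the saddle points. Whether they always coincide is an open problem.

For hyperbolic maps, Bedford and Smillie \cite{BS1} showed that $J=J^*$ and that the Fatou components are the basins of finitely many sinks. No such description holds in general: Berger and Biebler \cite{BB} constructed H\'enon maps with wandering components.

The H\'enon analogue of a polynomial without critical points on its Julia set is a map with a dominated splitting. Lyubich and Peters \cite{LP2} proved that if $f$ has a dominated splitting over $J$ and is \emph{substantially dissipative}, that is $|b|<d^{-2}$, then $J=J^*$ and there are finitely many Fatou components, all attracting or parabolic basins. Guerini and Peters \cite{GP} showed that, under the same bound on $b$, a splitting over $J^*$ suffices. For larger Jacobians, the known results assume expansion or uniform unstable geometry. Dujardin \cite{D2} proved that hyperbolicity of $J^*$ implies $J=J^*$. Bedford and Dujardin \cite{BD} deduced hyperbolicity from a dominated splitting over $J^*$ together with a uniform size of the unstable manifolds.

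We remove the restriction on the Jacobian, and we ask for the splitting only over $J^*$.

\begin{thm}\label{main}
Let $f$ be a complex H\'enon map with $|\Jac f|\le 1$ that has a dominated splitting over $J^*$. Then:
\begin{itemize}
\item $J=J^*$;
\item no Fatou component of $f$ is wandering;
\item there are finitely many Fatou components, and each is an attracting or a parabolic basin;
\item the set $\PP$ of non-hyperbolic periodic points is finite and consists of parabolic points. The points of any compact subset of $J\setminus\PP$ have local unstable manifolds of uniform size, which shrink uniformly under backward iteration. If $\PP$ is empty, then $f$ is hyperbolic.
\end{itemize}
\end{thm}

Parabolic cycles do occur, by the examples of Radu and Tanase \cite{RT}. The case $|b|=1$ follows at once from \cite{D2,BS1}, so the new range is $d^{-2}\le |b|<1$.

The hypothesis can also be read off from the stable manifolds of the saddles. The next statement answers, for dissipative maps, a question from \cite[\S2.4]{BD}.

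\begin{prop}\label{size}
A H\'enon map with $|\Jac f|<1$ has a dominated splitting over $J^*$ if and only if the local stable manifolds of its saddle points have uniform size.
\end{prop}

In \cite{LP2,GP} the bound $|b|<d^{-2}$ enters through Wiman's theorem, which cuts the stable manifolds into disks of bounded degree in a large bidisk. Our proof uses no such disks. We work in a small neighborhood of $J^*$, on the unstable manifold of a single saddle. We show that a local sheet of this manifold can be small only if it runs into the forward orbit of one of finitely many Fatou components. Wandering components are then excluded by looking at the times when they are smaller than ever before. The degree bounds of \cite{LP2} are replaced by the fact that the horizontal slices of a wandering orbit have summable areas. These last two ideas are modeled on the arguments of Denjoy and Schwartz for circle maps, and the overall aim is the same as in Ma\~n\'e's theorem \cite{M}. Once an unstable lamination is available away from $\PP$, we obtain $J=J^*$ by adapting Dujardin's proof in \cite{D2}.

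Section \ref{s:1d} outlines the argument in one variable. Section \ref{s:back} lists the results that we quote, and Section \ref{s:dom} develops the local theory. Section \ref{s:trans} treats non-recurrent components. The main technical result, Proposition \ref{exit}, is proved in Section \ref{s:sheets} and applied in Section \ref{s:lam}. Section \ref{s:JJ} shows that $J=J^*$, and Section \ref{s:cons} completes the proofs of the two statements above.

For real surface diffeomorphisms, the dynamics under a dominated splitting was described by Pujals and Sambarino \cite{PS}.

\section{The one-dimensional argument}\label{s:1d}

This section is an outline, meant as a guide. Nothing in it is used later.

Let $P$ be a polynomial with no critical point on its Julia set $J$ and, for simplicity, with no parabolic cycle. Suppose it has a wandering component. Consider the grand orbit of that component, together with all wandering grand orbits that contain a critical point. In each of them choose a point $q^i$, so late that all iterates are univalent on its component. By Koebe's theorem,
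$$
\theta^i_n:=|(P^n)'(q^i)|\asymp \dist(P^n(q^i),J)\longrightarrow 0 .
$$
Put $\Theta_n=\min_i\theta_n^i$. Let $n$ be a \emph{record time}, meaning that $\Theta_n\le\Theta_k$ for all $k\le n$, and let $q$ be the point that realizes $\Theta_n$.

All critical values of $P^n$ lie at distance at least $c\,\Theta_n$ from $J$. Let $z\in J$ be nearest to $P^n(q)$. The inverse branch sending $P^n(q)$ to $q$ is defined on the disk centered at $P^n(q)$ with $z$ on its boundary, and it extends to $D(z,c\,\Theta_n)$. Rescale by $\Theta_n$ and pass to a limit along record times. The limit map is non-constant, hence open. Its image lies in the filled Julia set and meets $J$, which is impossible.

For H\'enon maps we need a substitute for the bound $\dist(P^n(q),J)\lesssim\theta_n$, and one for the existence of inverse branches away from the critical values. These are Propositions \ref{paths} and \ref{exit}.

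\section{H\'enon maps: background}\label{s:back}

We use the standard objects from \cite{FM,BS1,BLS}. The sets $K^\pm$ consist of the points with bounded forward, respectively backward, orbit. We put $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The Green functions $G^\pm\ge0$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$.

The set $K$ is compact. The forward iterates of a bounded subset of $K^+$ are uniformly bounded and accumulate only on $K$, and likewise for $K^-$ and backward iterates. In particular $(f^n)_{n\geq0}$ is normal along every holomorphic disk in $K^+$. The measure of maximal entropy $\mu$ is mixing and has support $J^*$. There are finitely many periodic points of each period.

A \emph{Fatou component} is a component of $\inte K^+$. We call it \emph{recurrent} if one of its orbits accumulates at a point of $\inte K^+$, which forces it to be periodic. Otherwise we call it \emph{transient}. A transient component is either wandering or periodic. A periodic point is \emph{parabolic} if one of its multipliers is a root of unity.

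We quote the following results, in which $|b|<1$ and $p$ is any saddle point.

\begin{enumerate}
\item[(F1)] \cite{FM,BS2} The set $K^-$ has empty interior, so $K^-=J^-$. The unstable manifold $W^u(p)\simeq\C$ is dense in $K^-$.

\item[(F2)] \cite[\S9]{BLS}, \cite[Lemma 5.1]{DL} If a holomorphic disk meets both $K^-$ and its complement, then $W^u(p)$ crosses it transversally. The boundary of $K^+\cap W^u(p)$, in the intrinsic topology of $W^u(p)$, is contained in $J^*$.

\item[(F3)] \cite{BS2} A recurrent component $U$ is an attracting basin or a rotation basin. In the second case $U$ contains a closed curve $\Sigma\subset K$, biholomorphic to a disk or an annulus, on which the return map is an irrational rotation. In both cases each orbit in $U$ stays in a compact subset of $\inte K^+$.

\item[(F4)] (Snail lemma, \cite{LP1}) If $f^\tau(U)=U$ and $f^{\tau n}$ converges on the Fatou component $U$ to a point $a\in\partial U$, then $1$ is an eigenvalue of $df^\tau_a$. We then call $U$ a \emph{parabolic basin}. Each parabolic cycle has finitely many such basins \cite{U,H}.

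\item[(F5)] (Closing lemma, \cite{D1}) Every invariant probability measure supported on $J$ is supported on $J^*$.

\item[(F6)] \cite[Theorem 7.1, Corollary 7.4]{BS6}, in the form used in \cite[\S3]{D2}. For $\mu$-almost every $z$, the Riesz measure of $G^-|_{W^s(z)}$ is carried by the one-point components of $K^-\cap W^s(z)$.
\end{enumerate}

\section{Dominated splitting}\label{s:dom}

A \emph{dominated splitting} over $J^*$ is an invariant decomposition $E^s\oplus E^c$ into complex lines such that
$$
\|df^n|_{E^s_z}\|\le C\kappa^n\,\|df^n|_{E^c_z}\| \qquad (z\in J^*,\ n\ge0)
$$
for some $C>0$ and $\kappa<1$. Such a splitting is continuous. Hence the product of the two norms is comparable to $|b|^n$, and $E^s$ is uniformly contracted.

If $|b|=1$, then $E^c$ is also uniformly expanded. In that case $J=J^*$ by \cite{D2}, and Theorem \ref{main} follows from \cite{BS1}. \emph{From now on $|b|<1$.}

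We may replace $f$ by an iterate. So we assume that $f$ has a saddle fixed point $p$, and that $\|df|_{E^s}\|\le 10^{-2}\min(1,\|df|_{E^c}\|)$ on $J^*$. Let $\psi:\C\to W^u(p)$ be a linearizing parametrization:
$$
\psi(0)=p,\qquad f(\psi(\zeta))=\psi(\lambda\zeta),\qquad|\lambda|>1 .
$$

\subsection{Charts and cones}
Extend both line fields continuously to a neighborhood of $J^*$. For $z$ in it, let $(x_z,y_z)$ be affine coordinates centered at $z$, with unit basis vectors along $E^c_z$ and $E^s_z$. Let $B_z(r)$ be the bidisk of radius $r$ in this chart. The \emph{slope} of a vector $(X,Y)$ is $|Y/X|$. A \emph{chord} is the difference of two distinct points.

By continuity we can fix a compact neighborhood $N$ of $J^*$ and $\delta>0$ with the following properties. Suppose $z,f(z)\in N$. Let $(X,Y)$ be a chord or a tangent vector of $B_z(10\delta)$ in the chart at $z$, and let $(X',Y')$ be its image in the chart at $f(z)$. Then, for a number $A_z>0$ depending only on $z$:
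\begin{enumerate}
\item[(C1)] if $|Y|\le|X|$, then $|Y'|\le\frac14|X'|$ and $|X'|\ge\frac12A_z|X|$;
\item[(C2)] if $|X'|\le|Y'|$, then $|X|\le\frac14|Y|$ and $|Y'|\le\frac14\min(1,A_z)|Y|$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(C3)] if $z,z'\in N$ and $B_z(10\delta)$ meets $B_{z'}(10\delta)$, then a vector of slope at most $\frac13$ in one chart has slope at most $\frac12$ in the other.
\end{enumerate}

A non-zero tangent vector or a chord is \emph{horizontal} if it has slope at most $\frac12$ in every chart $z\in N$ for which it is based in $B_z(10\delta)$. A curve is horizontal if its tangent vectors are. By (C1) and (C3), horizontality is preserved along forward orbits that stay in these bidisks. At $a\in J^*$, the line $E^c_a$ is the only one whose whole backward orbit is horizontal. We fix $L\ge1$ with $\|df^{\pm1}\|\le L$ on $N$.

\subsection{Strong stable manifolds}
Write $z_n=f^n(z)$, and put
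$$
N^+=\{z: z_n\in N\ \ \forall n\ge0\},\qquad \Lambda=\{z: z_n\in N\ \ \forall n\in\mathbb Z\}.
$$
For $z\in N^+$ let
$$
O(z)=\{w: w_n\in B_{z_n}(\delta)\ \ \forall n\ge0\}.
$$

Let $w\in O(z)$, and pull back the vertical line through $w_n$ in the chart at $z_n$. By the usual graph transform, these pullbacks converge uniformly to a graph through $w$,
$$
\Ws(w)=\{x_z=\chi_w(y_z),\ |y_z|<2\delta\},\qquad |\chi_w'|\le\tfrac14 .
$$
When no base point is mentioned, we take $z=w$. We use the following standard properties.
\begin{itemize}
\item The map $f$ sends $\Ws(w)$ into $\Ws(w_1)$, contracting as in (C2). In particular $\Ws(w)\subset K^+$.
\item Two such graphs are equal or disjoint.
\item A vector transverse to $\Ws(w)$ is eventually mapped to vectors of slope at most $\frac14$.
\item The disk $\Ws(z)$ depends continuously on $z\in N^+$.
\item If $w$ varies holomorphically in $O(z)$, then so does $\chi_w$, since it is a uniform limit of functions that do.
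\end{itemize}
The global manifold $W^s(z)=\bigcup_n f^{-n}\Ws(z_n)$ is an increasing union of disks, separated by annuli of definite modulus. It is therefore biholomorphic to $\C$.

\begin{lemma}\label{tube}
Let $z\in N^+$, and let $\sigma:\D\to O(z)$ be an injective holomorphic map whose image has horizontal chords. Put $X=x_z\circ\sigma$ and $T=\bigcup_t\Ws(\sigma(t))$. Then $T$ is an open connected subset of $K^+\cap B_z(2\delta)$, and
$$
\int_\D|X'|^2\le C\Vol(T),
$$
with $C$ independent of $z$ and $\sigma$. If $\sigma(0)=z$ and $X(\D)\supset D(0,r)$, then $T\supset B_z(r/2)$.
\end{lemma}

\begin{proof}
Put $\chi(t,y)=\chi_{\sigma(t)}(y)$ and $Y=y_z\circ\sigma$. Distinct values of $t$ give distinct, hence disjoint, graphs. So $(t,y)\mapsto(\chi(t,y),y)$ is holomorphic and injective. Its image $T$ is thus open, and $\Vol(T)\asymp\iint|\partial_t\chi|^2$.

Differentiating $X(t)=\chi(t,Y(t))$ gives $|X'|\le|\partial_t\chi|+\frac18|X'|$. Since $|Y(t)|<\delta$, the submean inequality gives
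$$
|X'(t)|^2\le 4\,|\partial_t\chi(t,Y(t))|^2\le\frac{4}{\pi\delta^2}\int_{|y|<2\delta}|\partial_t\chi(t,y)|^2 .
$$
Now integrate in $t$.

For the last claim, use $X\in D(0,r)$ as the parameter. For $|y|<r/2$ we have $|\chi-X|\le\frac14|y-Y|\le r/4$, and Rouch\'e's theorem applies.
\end{proof}

We call $T$ the \emph{tube} through $\sigma(\D)$.

\begin{lemma}\label{local}
Let $z\in N^+\cap J^+$.
\begin{enumerate}
\item[(a)] No holomorphic disk that crosses $\Ws(z)$ transversally is contained in $K^+$. In particular $\Ws(z)\subset J^+$.
\item[(b)] Every point of the relative boundary of $K^-$ in $\Ws(z)$ is a limit of points of $\Ws(z)\cap W^u(p)\cap J^*$, and so lies in $J^*$.
\item[(c)] If $z\in\Lambda$, then $z$ lies on this relative boundary.
\end{enumerate}
Consequently $\Lambda\cap J^+=J^*$, and $W^u(p)\cap J^*$ is dense in $J^*$.
\end{lemma}

\begin{proof}
(a) Suppose that $Y\subset K^+$ crosses $\Ws(z)$ transversally at $w$. The iterates are normal along $Y$. So for some large $n$, a small piece of $f^n(Y)$ around $w_n$ lies in $O(z_n)$ and has horizontal chords. Its tube is an open subset of $K^+$ containing $z_n\in J^+$, a contradiction.

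(b) By (F2), $W^u(p)$ crosses $\Ws(z)$ transversally arbitrarily close to the given point. By (a), each crossing point is on the intrinsic boundary of $K^+\cap W^u(p)$. It lies in $J^*$, again by (F2).

(c) We have $z\in K$. If $K^-$ contained a neighborhood of $z$ in $\Ws(z)$, the maps $f^{-n}$ would be uniformly bounded there. But by (C2) their derivatives at $z$ along $\Ws(z)$ grow at least like $4^n$.
\end{proof}

\begin{lemma}\label{collapse}
Let $\sigma_j:\D\to\C^2$ be a bounded sequence of horizontal holomorphic immersions. Suppose that $\sigma_j(0)\to a\in J^*$ and $G^+\circ\sigma_j\to0$. Then $\sigma_j\to a$ locally uniformly.
\end{lemma}

\begin{proof}
Any limit $\sigma$ takes values in $K^+$. Apply Hurwitz's theorem to $(x_a\circ\sigma_j)'$ near $0$. It shows that $\sigma$ is either constant or, near $0$, parametrizes a graph of slope at most $\frac12$ through $a$. The second case contradicts Lemma \ref{local}(a).
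\end{proof}

\section{Transient components}\label{s:trans}

In this section $U$ is a transient component containing a point $q\in N^+$. We put $U_n=f^n(U)$ and
$$
\theta_n=\theta_n(q)=\|df^n_q\|.
$$
Note that $L^{-1}\theta_n\le\theta_{n+1}\le L\theta_n$.

\begin{lemma}\label{distortion}
\begin{enumerate}
\item[(a)] Every limit of the maps $f^n|_U$ is a constant in $J^*$. Hence $\theta_n\to0$. If $U$ is periodic, it is a parabolic basin.
\item[(b)] We have $\|df^n_w\|\asymp\theta_n$, uniformly in $n$ and in $w$ in a compact subset of $U$. For $w$ in some ball around $q$ and $v$ horizontal, $\|df^n_wv\|\asymp\theta_n\|v\|$.
\item[(c)] For each $w\in U$ there is $c>0$ such that, for all $n$, $U_n$ contains the ball of radius $c\,\theta_n$ around $w_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $h$ be a limit map. Since $U$ is transient, $h(q)\in\Lambda\cap J^+=J^*$. By equicontinuity, $O(q)$ contains a small straight horizontal disk $Y$ centered at $q$. Lemma \ref{collapse} shows that $h$ is constant on $Y$. So it is constant on the tube through $Y$, and hence on $U$.

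If $U$ has period $\tau$, the limits of $f^{\tau n}|_U$ belong to the finite set of fixed points of $f^\tau$. As $q_{\tau(n+1)}-q_{\tau n}\to0$, there is only one limit, and (F4) applies.

(b) Let $z\in N^+$. Put $\Phi_n=x_{z_n}\circ f^n$ and $\partial=\partial/\partial x_z$. By (C1) and (C2), at any point of $O(z)$ the vectors tangent to the stable manifold are stretched by $df^n$ less than any horizontal vector, up to a uniform constant. It follows that on $O(z)$
$$
\|df^nv\|/\|v\|\asymp\|df^n\|\asymp|\partial\Phi_n|\qquad\text{for horizontal }v.
$$

Let $w\in\inte O(z)$, and let $Y\subset O(z)$ be a straight horizontal disk centered at $w$. By (C1), $\Phi_n$ is univalent on $Y$. Koebe's theorem gives $|\Phi_n-\Phi_n(w)|\le C|\partial\Phi_n(w)|$ on the concentric disk $\frac12Y$. Along each local stable manifold, $\Phi_n$ varies by at most
$$
C\prod_{i<n}(A_{z_i}/4)\le C|\partial\Phi_n(w)|.
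$$
So the functions $(\Phi_n-\Phi_n(w))/\partial\Phi_n(w)$ are uniformly bounded on the tube through $\frac12Y$. By Cauchy's estimates, $|\partial\Phi_n|\asymp|\partial\Phi_n(w)|$ on a neighborhood of $w$ that does not depend on $n$.

Taking $z=w=q$ proves the second claim. For the first, let $E\subset U$ be compact and connected, with $q\in E$. By (a), $f^m(E)\subset\inte O(q_m)$ for some $m$. Cover $f^m(E)$ by finitely many neighborhoods as above.

(c) By (a) we may replace $w$ by an iterate lying in $N^+$. Let $Y\subset O(w)$ be a straight horizontal disk centered at $w$. By (b) and Koebe's one-quarter theorem, $x_{w_n}(f^nY)$ contains a disk $D(0,c\,\theta_n)$. Now apply Lemma \ref{tube}.
\end{proof}

The next proposition says that a wandering orbit stays within distance $O(\theta_n)$ of $J^*$, and that this distance is realized along $W^u(p)$.

\begin{prop}\label{paths}
Suppose that $U$ is wandering. Then there are an integer $m\ge 0$, a bounded domain $D\subset\C$, a point $\zeta_0\in D$ with $\psi(\zeta_0)\in U_m$, and a constant $C$ with the following property. For every $n\ge0$ there is a path $\gamma_n:[0,1]\to D$ such that
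$$
\gamma_n(0)=\zeta_0,\qquad\psi(\gamma_n(1))\in J^*,\qquad\diam f^n(\psi(\gamma_n))\le C\theta_n .
$$
Moreover, the chord from $f^k\psi(\zeta_0)$ to $f^k\psi(\gamma_n(1))$ is horizontal for every $k\ge0$.
\end{prop}

\begin{proof}
Let $a\in J^*$ be an accumulation point of $(q_n)$. By Lemma \ref{local}, $W^u(p)$ meets $\Ws(a)$ at a point $\psi(\zeta_*)\in J^*$ as close to $a$ as we like. At that point it is tangent to $E^c$. Choose a small topological disk $D\ni\zeta_*$ such that $\psi(D)\subset B_a(\delta/4)$ is a graph of slope at most $\frac14$ over a round disk.

Let $m$ be large, with $q_m$ close to $a$. Then $\Ws(q_m)$ crosses $\psi(D)$ at a point $\psi(\zeta_0)$, and $\zeta_0\to\zeta_*$ as $q_m\to a$. By Lemma \ref{tube} we have $\Ws(q_m)\subset U_m$, so $\psi(\zeta_0)\in U_m$. Also $f^n\psi(\zeta_0)\in B_{q_{m+n}}(\delta/2)$ for all $n\geq0$.

By equicontinuity, $\zeta_0$ is an interior point of $\{\zeta\in D:\psi(\zeta)\in O(q_m)\}$. Let $V$ be the component of the interior of this set that contains $\zeta_0$. It is simply connected, by the maximum principle. Let $\sigma:\D\to V$ be a Riemann map with $\sigma(0)=\zeta_0$, and put
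$$
\varphi_n(t)=x_{q_{m+n}}\bigl(f^n\psi\sigma(t)\bigr)-x_{q_{m+n}}\bigl(f^n\psi(\zeta_0)\bigr),\qquad
\varphi_n^*(\omega)=\sup_{0\le r<1}|\varphi_n(r\omega)|
$$
for $|\omega|=1$. By (C1), $f^n\psi(V)$ has horizontal chords, so $\varphi_n$ is univalent.

The tube through $f^n\psi(V)$ lies in $U_{m+n}\cap\mathbb B$, where $\mathbb B$ is a fixed large ball. We use in turn the Hardy--Littlewood maximal theorem \cite{Du}, the bound of the $H^2$ norm by the Dirichlet integral, and Lemma \ref{tube}:
$$
\sum_{n\ge0}\|\varphi_n^*\|_{L^2}^2\le C\sum_{n\ge0}\int_\D|\varphi_n'|^2\le C'\sum_{k\ge m}\Vol(U_k\cap\mathbb B).
$$
The $U_k$ are disjoint, so the right side tends to $0$ as $m\to\infty$.

Given $\varepsilon>0$, we can therefore fix $m$ so that the set
$$
E=\{\omega:\ \sigma\text{ has a radial limit }\sigma(\omega),\text{ and }\varphi_n^*(\omega)\le\varepsilon\ \ \forall n\ge0\}
$$
has at least half the measure of the circle. We take $\varepsilon$ small, depending only on $D$ and $\delta$. Then for $\omega\in E$ the point $\sigma(\omega)$ lies in $D\cap\partial V$, and
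$$
f^n\psi\sigma(\omega)\in B_{q_{m+n}}(3\delta/4)\qquad\text{for all }n\ge0 .
$$
In particular $\psi\sigma(\omega)\in K^+$. If $\sigma(\omega)$ were an interior point of $\psi^{-1}(K^+)$, the maps $f^n\psi$ would be equicontinuous there, and $\sigma(\omega)$ would belong to $V$. Hence $\psi\sigma(\omega)\in J^*$ by (F2).

Finally, a univalent function vanishing at $0$ has $H^{1/4}$ norm bounded by a universal multiple of its derivative at $0$ (Prawitz's theorem, see \cite{Du}). With the maximal theorem this gives
$$
\int(\varphi_n^*)^{1/4}\le C|\varphi_n'(0)|^{1/4}.
$$
Moreover $|\varphi_n'(0)|\le C\theta_n$ by Lemma \ref{distortion}(b). So for each $n$ there is $\omega\in E$ with $\varphi_n^*(\omega)\le C\theta_n$. We take $\gamma_n(r)=\sigma(r\omega)$.
\end{proof}

\section{Sheets of an unstable manifold}\label{s:sheets}

Let $N_0$ be the open $\eta$-neighborhood of $J^*$, where $\eta$ will be fixed below and $\overline{N_0}\subset N$. Put
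$$
\GG=\{\zeta\in\C:\ \psi(\lambda^{-k}\zeta)\in N_0\ \ \forall k\ge0\}.
$$
This set is open and contains $\psi^{-1}(J^*)$. Its complement is invariant under $\zeta\mapsto\lambda\zeta$. By (C1), $\psi$ is horizontal on $\overline\GG$.

Write $\langle\zeta\rangle=\max(1,|\zeta|)$, and define $\alpha\geq 1$ by $|\lambda|^\alpha=|\lambda|L$. Note that $\alpha$ does not depend on $\eta$. From $\psi'(\zeta)=\lambda^{-k}df^k\,\psi'(\lambda^{-k}\zeta)$ we get
\begin{equation}\label{lower}
\|\psi'(\zeta)\|\ge c\,\langle\zeta\rangle^{-\alpha}\qquad(\zeta\in\overline\GG).
\end{equation}

By Lemma \ref{local}(a), the set $\psi^{-1}(J^*)$ is nowhere dense. Choose a finite set $F$, disjoint from it, such that every point of $\{|\zeta|\le|\lambda|\}$ is within $1/(8\alpha)$ of $F$. We now fix $\eta$ so small that $\psi(F)\cap N_0=\emptyset$. Then $\GG$ misses all the sets $\lambda^kF$ with $k\ge0$, and so
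\begin{equation}\label{porous}
\dist(\zeta,\C\setminus\GG)\le\frac{\langle\zeta\rangle}{8\alpha}\qquad(\zeta\in\C).
\end{equation}

Let $\zeta\in\GG$ and $z=\psi(\zeta)$. Let $\rho(\zeta)$ be the largest $\rho\le\delta$ for which there is a holomorphic map
$$
g:D(0,\rho)\to\GG,\qquad g(0)=\zeta,\qquad x_z(\psi(g(t)))=t .
$$
The map $g$ is univalent. The image of $\psi\circ g$ is a graph of slope at most $\frac12$ in $B_z(\delta)$. We call it the \emph{sheet} at $\zeta$.

\begin{lemma}\label{sheet}
Let $\rho=\rho(\zeta)$. The map $g$ satisfies
\begin{equation}\label{growth}
\langle g(t)\rangle\le\langle\zeta\rangle\,(1-|t|/\rho)^{-1/(2\alpha)},
\end{equation}
and it extends continuously to the closed disk. If $\rho<\delta$, there is $t$ with $|t|=\rho$ such that the backward orbit of $\psi(g(t))$ lies in $\overline{N_0}$ and meets $\partial N_0$.
\end{lemma}

\begin{proof}
By Koebe's one-quarter theorem and \eqref{porous},
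$$
(\rho-|t|)\,|g'(t)|\le\frac{\langle g(t)\rangle}{2\alpha}.
$$
Integrating along radii gives \eqref{growth}.

Since $\psi$ is horizontal, \eqref{lower} gives $|g'|\le C\langle g\rangle^\alpha$. By \eqref{growth}, $|g'(t)|$ is at most a constant times $(\rho-|t|)^{-1/2}$, so $g$ is bounded. Then $g'$ is bounded too, and $g$ extends to the closed disk.

Suppose the closed disk is mapped into $\GG$. As $(x_z\circ\psi)'$ does not vanish on its image, $g$ extends holomorphically to a larger disk, with values in $\GG$. So if $\rho<\delta$, some boundary value of $g$ lies in $\partial\GG$. This is the last claim.
\end{proof}

Put
$$
Q=\Lambda\cap\partial N_0 .
$$
By Lemma \ref{local}, $Q$ is a compact subset of $\inte K^+$. \emph{It therefore meets only finitely many Fatou components.} Our main technical result says that every small sheet is caused by one of them.

\begin{prop}\label{exit}
Suppose that $\psi(\zeta_j)\in J^*$ and $\rho_j:=\rho(\zeta_j)\to0$. Let $n_j\ge0$ be integers such that $|\zeta_j|=O(|\lambda|^{n_j})$. After passing to a subsequence, there are a point $q\in Q$ in a transient component, points $w^j\to q$, and integers $k_j\to\infty$ such that $f^{k_j}(w^j)$ lies on the boundary of the sheet at $\zeta_j$, and
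$$
\theta_{k_j}(q)=o(\rho_j),\qquad\theta_{\min(k_j,n_j)}(q)=o(\rho_j).
$$
\end{prop}

\begin{proof}
Let $g_j$ parametrize the sheet at $\zeta_j$. Lemma \ref{sheet} gives $t_j$ and $k_j\ge 0$, with $|t_j|=\rho_j$, such that
$$
w^j:=f^{-k_j}\psi(g_j(t_j))\in\partial N_0 .
$$
The points $f^{k_j}(w^j)$ tend to the invariant set $J^*$, so $k_j\to\infty$. The orbit of $w^j$ lies in $\overline{N_0}$ at all times up to $k_j$. We may therefore assume $w^j\to q\in Q$. By equicontinuity at $q$, the points $f^{k_j}(q)$ also tend to $J^*$. By (F3), the component $U$ of $q$ is transient.

Consider the maps
$$
\sigma_j(s)=f^{-k_j}\psi(g_j(st_j)),\qquad |s|\le1 .
$$
They are horizontal and take values in $\overline{N_0}$. They satisfy $\sigma_j(0)\in J^*$ and $G^+\circ\sigma_j=O(d^{-k_j})$. By Lemma \ref{collapse}, $\dist(\sigma_j(s),J^*)\to0$ locally uniformly in $\D$.

Let $B\Subset U$ be a ball around $q$ as in Lemma \ref{distortion}(b). Let $1-\varepsilon_j$ be the last $s\in[0,1]$ with $\sigma_j(s)\in\partial B$. Since $\overline B$ is disjoint from $J^*$, we have $\varepsilon_j\to0$.

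The arc $\sigma_j([1-\varepsilon_j,1])$ is horizontal. It lies in $\overline B$ and joins $\partial B$ to $w^j$, so its length is bounded below. Its image under $f^{k_j}$ thus has length at least $c\,\theta_{k_j}$. That image is the part of the sheet over a segment of length $\varepsilon_j\rho_j$. Hence
\begin{equation}\label{first}
\theta_{k_j}\le C\varepsilon_j\rho_j=o(\rho_j).
\end{equation}

It remains to treat the indices with $k_j>n_j$. The point $\sigma_j(1-\varepsilon_j)\in\partial B$ stays away from $p=\psi(0)$. Therefore $|g_j((1-\varepsilon_j)t_j)|\ge c|\lambda|^{k_j}$. By \eqref{growth},
$$
|\lambda|^{k_j}\le C|\lambda|^{n_j}\varepsilon_j^{-1/(2\alpha)},
\qquad\text{so}\qquad
L^{k_j-n_j}\le|\lambda|^{\alpha(k_j-n_j)}\le C\varepsilon_j^{-1/2}.
$$
Together with \eqref{first}, this gives
$$
\theta_{n_j}\le L^{k_j-n_j}\theta_{k_j}\le C\varepsilon_j^{1/2}\rho_j=o(\rho_j).\qedhere
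$$
\end{proof}

\section{Wandering components and the unstable lamination}\label{s:lam}

\begin{prop}\label{nowander}
No wandering component meets $N^+$.
\end{prop}

\begin{proof}
Suppose that one does. List it, together with all wandering components that meet $Q$, as $U^1,\dots,U^l$. Choose points $q^i\in U^i\cap N^+$, and put
$$
\Theta_n=\min_i\theta_n(q^i).
$$
These numbers are positive and tend to $0$. So there are times $n_j\to\infty$ with $\Theta_{n_j}\le\Theta_k$ for all $k\le n_j$. We may assume that the minimum defining $\Theta_{n_j}$ is always attained by the same component $U$.

Apply Proposition \ref{paths} to $U$, and put
$$
\zeta_j=\lambda^{n_j}\gamma_{n_j}(1),\qquad z^j=\psi(\zeta_j)\in J^*,\qquad v^j=f^{n_j}\psi(\zeta_0),\qquad \rho_j=\rho(\zeta_j).
$$
Then $|\zeta_j|=O(|\lambda|^{n_j})$. The path $\psi(\lambda^{n_j}\gamma_{n_j})$ joins $v^j$ to $z^j$ and has diameter $O(\Theta_{n_j})$.

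We claim that
\begin{equation}\label{small}
\rho_j=O(\Theta_{n_j}).
\end{equation}
Otherwise $\rho_j/\Theta_{n_j}\to\infty$ along a subsequence. Then $x_{z^j}\circ\psi$ maps the path $\lambda^{n_j}\gamma_{n_j}$ into $D(0,\rho_j/2)$. By uniqueness of lifts, the path lies in $g_j(D(0,\rho_j/2))$, where $g_j$ parametrizes the sheet at $\zeta_j$. So each of the maps $s\mapsto f^{-n_j}\psi(g_j(\rho_js))$ takes the value $\psi(\zeta_0)\notin J^*$ somewhere in $|s|<\frac12$. This contradicts Lemma \ref{collapse}, and proves \eqref{small}.

Proposition \ref{exit} now provides $q\in Q$, $w^j$ and $k_j$. Let $U'$ be the component of $q$.

\smallskip
\emph{Case 1: $U'$ is wandering.} Then $U'=U^i$ for some $i$, and $\theta_k(q)\asymp\theta_k(q^i)$ by Lemma \ref{distortion}(b). By the choice of $n_j$,
$$
\Theta_{n_j}\le\Theta_{\min(k_j,n_j)}\le C\,\theta_{\min(k_j,n_j)}(q)=o(\rho_j).
$$
This contradicts \eqref{small}.

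\smallskip
\emph{Case 2: $U'$ is periodic,} of period $\tau$. By Lemma \ref{distortion}(a) we may assume that $u^j:=f^{k_j}(w^j)$ converges to a fixed point $a\in J^*$ of $f^\tau$, and $df^\tau_a$ is the identity on $E^c_a$. The points $z^j$ and $v^j$ also converge to $a$.

Put $H=f^\tau-\mathrm{id}$. The points $w^j$ and $f^\tau(w^j)$ can be joined by paths of bounded length in a fixed compact subset of $U'$. So Lemma \ref{distortion}(b) gives
$$
\|H(u^j)\|\le C\,\theta_{k_j}(q)=o(\rho_j)=o(\Theta_{n_j}).
$$

Both chords $u^j-z^j$ and $v^j-z^j$ have size $O(\Theta_{n_j})$. We check that their directions converge to $E^c_a$. For each fixed $k$ and all large $j$, the chord from $f^{-k}(z^j)$ to $f^{-k}(v^j)$ is horizontal, by Proposition \ref{paths}. So any limit direction of $v^j-z^j$ has a horizontal backward orbit, and must be $E^c_a$. For the same reason the tangent lines to the sheets at $\zeta_j$ converge uniformly to $E^c_a$. This settles $u^j-z^j$.

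Since $dH_a$ vanishes on $E^c_a$, it follows that
$$
\|f^\tau(v^j)-v^j\|=\|H(v^j)\|\le\|H(u^j)\|+o(\Theta_{n_j})=o(\Theta_{n_j}).
$$
By Lemma \ref{distortion}(c), $U_{m+n_j}$ contains the ball of radius $c\,\Theta_{n_j}$ around $v^j$. For large $j$ it therefore contains $f^\tau(v^j)\in U_{m+n_j+\tau}$. This is impossible, since $U$ is wandering.
\end{proof}

It follows that every transient component meeting $Q$ is a parabolic basin. Let $\PP\subset J^*$ be the union of the corresponding parabolic cycles. This set is finite. We will see in Section \ref{s:cons} that it is the set named in Theorem \ref{main}.

An \emph{unstable disk} is a horizontal graph all of whose backward images are horizontal and contained in $\overline{N_0}$. Sheets are unstable disks, and so are their locally uniform limits. An unstable disk lies in $K^-$, and it is tangent to $E^c$ at its points in $J^*$.

\begin{corollary}\label{lam}
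Let $a\in J^*\setminus\PP$. There are $r>0$ and a family $\LL_a$ of pairwise disjoint unstable disks, all graphs over $\{|x_a|<r\}$, that covers a neighborhood $X$ of $a$ in $J^*$. The diameters of their backward images tend to $0$ uniformly, and $\|df^{-n}|_{E^c}\|\to0$ uniformly on $X$.
\end{corollary}

\begin{proof}
Suppose that $\psi(\zeta_j)\in J^*$ converges to $a$ and $\rho(\zeta_j)\to0$. Proposition \ref{exit} then shows that $a$ is an accumulation point of an orbit in a transient component meeting $Q$. So $a\in\PP$, a contradiction.

Hence the sheets at the points of $W^u(p)\cap J^*$ near $a$ contain graphs over a fixed disk $\{|x_a|<2r\}$. Since $\psi$ is injective, two of these graphs are equal or disjoint. By Hurwitz's theorem the same is true of their limits. The limits cover a neighborhood of $a$ in $J^*$, because $W^u(p)\cap J^*$ is dense in $J^*$. Let $\LL_a$ consist of their restrictions to $\{|x_a|<r\}$.

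Take any sequence of the larger disks and any $n_j\to\infty$. Lemma \ref{collapse} applies to their images under $f^{-n_j}$. This gives the uniform shrinking, and Cauchy's estimates give the last claim.
\end{proof}

\section{Equality of the two Julia sets}\label{s:JJ}

This section follows the scheme of \cite[\S3]{D2}, where $J^*$ is assumed hyperbolic. Corollary \ref{lam} supplies the unstable holonomy that the scheme needs. Topological notions inside a stable manifold refer to its intrinsic topology.

\begin{prop}\label{nodisk}
If $z\in N^+\cap J^+$, then $K^-\cap W^s(z)$ has empty interior in $W^s(z)$.
\end{prop}

\begin{proof}
Suppose that $\Omega$ is a component of this interior. It is simply connected by the maximum principle. By Liouville's theorem it is not all of $W^s(z)$. So $\partial\Omega$ is infinite. By Lemma \ref{local}, $\partial\Omega\subset J^*$ and $\Omega\cap J^*=\emptyset$. Choose $a\in\partial\Omega\setminus\PP$.

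\smallskip
\emph{Holonomy.} The family $\LL_a$ is a holomorphic motion over $\{|x_a|<r\}$. By S\l odkowski's theorem \cite{Sl} it extends to a continuous family of disjoint holomorphic graphs that fills $\{|x_a|<r\}\times\C$. The graphs passing close to $a$ are $C^1$-close, over $\{|x_a|<r/2\}$, to the leaf through $a$.

So we can fix a small disk $\Delta\subset\Ws(a)$ around $a$ with the following property. For every $a'\in J^*$ near $a$, sliding along the graphs gives a homeomorphism $h$ from a neighborhood of $\overline\Delta$ onto an open subset of $\Ws(a')$.

Both $h$ and $h^{-1}$ preserve $J^*$. Indeed, a point of $J^*$ near $a$ lies on a leaf of $\LL_a$. The point near $a$ where this leaf meets $\Ws(a)$ or $\Ws(a')$ has its past in $\overline{N_0}$ and its future in $N$. It lies in $J^+$ by Lemma \ref{local}(a), hence in $\Lambda\cap J^+=J^*$.

We choose $a'$ to be $\mu$-generic, so that it satisfies (F6) and its forward orbit is dense in $J^*$. Let $\Omega_0$ be a component of $\Omega\cap\Delta$, and put $\Omega'=h(\Omega_0)$ and $\Delta'=h(\Delta)$. Then $\Omega'$ is simply connected and disjoint from $J^*$. The set $\partial\Omega'\cap\Delta'$ is non-empty and contained in $J^*$. By Lemma \ref{local}(b), $\Omega'$ misses the relative boundary of $K^-$. It is therefore either disjoint from $K^-$ or contained in it.

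\smallskip
\emph{Case 1: $G^->0$ on $\Omega'$.} Let $u=G^-$ on $\Omega'$ and $u=0$ on $\Delta'\setminus\Omega'$. Since $G^-$ vanishes on $\partial\Omega'\cap\Delta'$, both $u$ and $G^--u$ are continuous and subharmonic on $\Delta'$. The function $u\ge0$ vanishes somewhere but not everywhere, so it is not harmonic. Its Riesz measure is supported on $\partial\Omega'\cap\Delta'$ and is dominated by that of $G^-$. So the Riesz measure of $G^-$ charges $\partial\Omega'\cap\Delta'$.

On the other hand, $\partial\Omega'$ is a non-degenerate continuum, because $\Omega'$ is bounded and simply connected. Hence each point of $\partial\Omega'\cap\Delta'$ lies in a non-degenerate continuum contained in $K^-\cap\Delta'$. This contradicts (F6).

\smallskip
\emph{Case 2: $\Omega'\subset K^-$.} We first show that all components of $K^-\cap W^s(a')$ are compact. By (F6) there is a one-point component $\{a''\}$, and $a''\in J^*$ by Lemma \ref{local}(b). It is surrounded by a Jordan curve in $\Ws(a'')\setminus K^-$. By continuity, for every $w\in J^*$ near $a''$, a neighborhood of $w$ of definite size in $\Ws(w)$ is surrounded by such a curve. The orbit of $a'$ comes close to $a''$ infinitely often. So every point of $W^s(a')$ has an iterate surrounded by one of these curves, and its component is compact.

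Thus $\Omega'$ lies in a relatively compact component $\Omega''$ of the interior of $K^-\cap W^s(a')$, and $\partial\Omega''\subset J^*$. Choose $n$ so that $f^n(a')$ is very close to $a$ and $f^n(\overline{\Omega''})$ is a very small subset of $\Ws(f^n(a'))$.

The graphs of the extended motion through $f^n(\Omega'')$ fill an open subset of $\C^2$. Its slice by any line $\{x_a=\text{const}\}$ is a bounded domain whose boundary lies on leaves of $\LL_a$, hence in $K^-$. By the maximum principle the whole open set lies in $K^-$. This contradicts (F1).
\end{proof}

\begin{corollary}\label{JJ}
$J=J^*$.
\end{corollary}

\begin{proof}
By Proposition \ref{nodisk} and Lemma \ref{local}(b), we have $J\cap N^+=J^*$.

Suppose that $z\in J\setminus J^*$. No iterate of $z$ lies in $N^+$, so its forward orbit leaves $N$ infinitely often. By (F5) this orbit accumulates on $J^*$. It therefore contains arbitrarily long segments in $N$, each preceded by a point outside $N$. A limit $w$ of the initial points of these segments lies in $J\cap N^+=J^*$, while $f^{-1}(w)\notin\inte N$. This contradicts the invariance of $J^*$.
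\end{proof}

\section{Consequences}\label{s:cons}

We now know that $K\setminus N_0$ is a compact subset of $\inte K^+$.

\begin{lemma}\label{parab}
Every transient component is a parabolic basin of a cycle in $\PP$. In particular there are finitely many transient components, and none is wandering.
\end{lemma}

\begin{proof}
The orbits in a transient component accumulate only on $J=J^*$, so some image of the component meets $N^+$. By Proposition \ref{nowander} and Lemma \ref{distortion}(a), it is a parabolic basin. Along its limit cycle $\|df^{-n}|_{E^c}\|$ does not tend to $0$. By Corollary \ref{lam} the cycle lies in $\PP$. Finiteness follows from (F4).
\end{proof}

\begin{lemma}\label{rot}
There are no rotation basins.
\end{lemma}

\begin{proof}
Let $\Sigma$ be as in (F3). The set $\overline\Sigma\setminus\Sigma$ lies in $J$. It is infinite, for otherwise a polynomial vanishing on it but not on $\Sigma$ would violate the maximum principle. Choose a point $a\notin\PP$ in it.

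We claim that every $\zeta$ with $\psi(\zeta)$ close to $a$ lies in $\GG$, and that $\rho(\zeta)$ is bounded below for such $\zeta$. If not, Lemma \ref{sheet} and the definition of $\GG$ give points $u^j\in K^-$ with $u^j\to a$, and integers $k_j\ge0$ with $f^{-k_j}(u^j)\notin N_0$. Then $k_j\to\infty$. A subsequence of $f^{-k_j}(u^j)$ converges to a point $q\in K\setminus N_0\subset\inte K^+$. By equicontinuity, $f^{k_j}(q)\to a$. So $q$ lies in a transient component, and $a\in\PP$ by Lemma \ref{parab}. This contradiction proves the claim.

By (F1), every point of $K^-$ close to $a$ therefore lies on an unstable disk of definite size. Take such a point $z\in\Sigma$. If $z$ is close enough to $a$, its disk crosses $\Ws(a)$ at a point of $\Lambda\cap J^+=J^*$. By Lemma \ref{collapse}, a tangent vector $v\neq0$ to the disk at $z$ satisfies $df^{-n}_z(v)\to0$.

On $T_z\Sigma$ the norms of $df^{-n}$ are bounded above and below. So $v\notin T_z\Sigma$, and it follows that $\det df^{-n}_z\to0$. This contradicts $|b|<1$.
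\end{proof}

\begin{lemma}\label{sinks}
There are finitely many attracting cycles.
\end{lemma}

\begin{proof}
It is enough to show that the basin of every attracting cycle meets the compact set $K\setminus N_0$. The cycle lies in $K^-$, so by (F1) its basin contains a point $\psi(\zeta)$. This point is in $K$. If its orbit is not contained in $N_0$, we are done.

Otherwise $\lambda^n\zeta\in\GG$ for all $n\geq0$. Let $g_n$ parametrize the sheet at $\lambda^n\zeta$. Cauchy's estimate for the bounded maps $f^{-n}\circ\psi\circ g_n$ gives
$$
\rho(\lambda^n\zeta)\le C\,\|df^n_{\psi(\zeta)}\|\longrightarrow0 .
$$
For large $n$ the closed sheet thus lies in the basin, and hence in $K$. By Lemma \ref{sheet}, one of its points has a preimage in $\partial N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first three statements are Corollary \ref{JJ} and Lemmas \ref{parab}--\ref{sinks}.

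A periodic point in $\inte K^+$ lies in a recurrent component, so it is a sink. A periodic point in $J\setminus\PP$ is a saddle, by Corollary \ref{lam}. Hence $\PP$ is exactly the set of non-hyperbolic periodic points. Corollary \ref{lam} also provides the unstable manifolds. If $\PP$ is empty, it gives $n$ with $\|df^{-n}|_{E^c}\|\le\frac12$ on all of $J$, so $f$ is hyperbolic.
\end{proof}

It remains to prove Proposition \ref{size}. Following \cite{BD}, \emph{uniform size} means that for some $r>0$ and every saddle $p$, the manifold $W^s(p)$ contains a graph through $p$ of slope at most $1$ over the disk of radius $r$ in its tangent line.

\begin{proof}[Proof of Proposition \ref{size}]
A dominated splitting gives uniform size, by the construction of $\Ws$ in Section \ref{s:dom}.

Conversely, assume uniform size. By \cite[\S2.1]{BD} the local stable manifolds of the saddles extend to a lamination whose leaves $\mathcal W(z)$ cover $J^*$. Its tangent lines form a continuous invariant line field $E^s$ over $J^*$.

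Let $\nu$ be an ergodic measure on $J^*$. Its Lyapunov exponents $\chi^-\le\chi^+$ have sum $\log|b|$. We have $\chi^+\ge0$, since otherwise the Pesin stable set of a typical point would be a neighborhood of that point in $K^+$. So $\chi^-\le\log|b|<0$, and a typical point $z$ has a local Pesin stable disk $W$, tangent to the Oseledets line of $\chi^-$.

As in \cite{BD}, $W$ coincides with $\mathcal W(z)$ near $z$. Indeed, $\mathcal W(z)$ is a limit of stable disks of saddles from distinct cycles. The disk $W$ meets the stable manifold of at most one cycle. An isolated intersection of $W$ with $\mathcal W(z)$ would persist, which is impossible.

Hence $\int\log\|df|_{E^s}\|\,d\nu\le\log|b|$ for every invariant measure $\nu$ on $J^*$. By compactness, for each $\varepsilon>0$ there is $C$ such that
$$
\|df^n|_{E^s}\|\le C|b|^ne^{\varepsilon n}\qquad\text{on }J^* .
$$
The norm of $df^n$ on the quotient $\C^2/E^s$ is then at least $C^{-1}e^{-\varepsilon n}$.

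The lines transverse to $E^s$ form a bundle of affine lines over $J^*$. The differential $df^n$ acts on its fibers by affine maps of ratio at most $C^2|b|^ne^{2\varepsilon n}$. For small $\varepsilon$, the contraction principle gives a continuous invariant section $E^c$. The splitting $E^s\oplus E^c$ is dominated.
\end{proof}

\end{document}
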